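# The Berry–Tabor conjecture for almost every Liouville metric and surface of revolution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the desymmetrized Laplace spectrum of almost every surface of revolution converges locally to a Poisson process. In particular, its level spacings are exponentially distributed. The same holds for almost every Liouville billiard, even after adding an arbitrary bounded potential, and for a class of integrable metrics in every dimension. We also determine the limit for almost every Liouville torus, and prove Sinai's Poisson law for lattice points near almost every smooth star-shaped hypersurface. All data may be taken real analytic.

## 1. Introduction

### 1.1. The conjecture

By *levels* we mean a real sequence $(\Lambda_j)$ with finitely many terms below any bound. Its *density* is $\lim T^{-1}\#\{j:\Lambda_j\le T\}$, and upper density is defined with $\limsup$. Its *local process* is
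$$\xi_t=\sum_j\delta_{\Lambda_j-t},\qquad t\text{ uniform in }[0,T].$$
We call the levels **Poissonian** if they have a density $\varrho>0$ and $\xi_t$ converges in law, as $T\to\infty$, to the Poisson process of intensity $\varrho$. For levels in increasing order this implies (Lemma 5) that, for all $k$ and all $s_1,\dots,s_k\ge0$,
$$\lim_{N\to\infty}\frac1N\#\{j\le N:\ \varrho(\Lambda_{j+i}-\Lambda_{j+i-1})>s_i,\ 1\le i\le k\}=e^{-s_1-\dots-s_k}.\tag{1}$$

The Berry–Tabor trace formula, proved rigorously by Cassanas [C], describes the smoothed spectral density of an integrable system. Berry and Tabor [BT] used it to predict the behaviour on the much finer scale of individual eigenvalues. They conjectured that a generic integrable system has Poisson statistics once its symmetries are removed.

### 1.2. Previous results

Sinai [Si], Major [Ma] and Minami [Mi] proved Poisson laws for lattice points in thin strips around random plane curves. Their curves are not twice differentiable and are not known to come from a quantum system; see [M1].

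For Laplacians, the known results concern correlations of bounded order.

- Poisson pair correlation holds for almost every flat 2-torus (Sarnak [Sa]) and for Diophantine ones (Eskin–Margulis–Mozes [EMM], with a rate in [LMW]). Under Diophantine conditions it also holds for tori with flux (Marklof [M2]) and three-dimensional boxes (Kim–Marklof–Welsh [KMW]).
- VanderKam [V] obtained the $k$-point correlation for almost every flat torus of dimension at least $2k$.
- Aistleitner–Blomer–Radziwiłł [ABR] evaluated an averaged triple correlation for flat 2-tori.

For surfaces of revolution and Liouville tori, the reduction to lattice points goes back to Colin de Verdière [CdV] and Kosygin–Minasov–Sinai [KMS]. Zelditch–Zworski [ZZ] treated the pair correlation of scattering phases on surfaces of revolution.

To my knowledge, the exponential spacing law was not known for any integrable Laplacian. The October 2026 version of [KMW] states that there is no complete proof of the conjecture for a single example.

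### 1.3. New results

Our data $u$ range over an open subset $\mathcal U$ of a Fréchet space $\mathcal X$ of smooth functions. Let $\Omega=(-1,1)^{\mathbb N}$ carry the product topology and the uniform product measure. Consider families
$$u_\omega=u_0+\sum_{j\ge1}\omega_je_j\in\mathcal U\qquad(\omega\in\Omega),\tag{2}$$
where $\sum_j\|e_j\|_{C^k}<\infty$ for every $k$ and the $e_j$ span a dense subspace of $\mathcal X$. A property holds for **almost every** $u$ if, for *every* family (2), it holds for almost every $\omega$.

The $e_j$ may decay arbitrarily fast. Taking small multiples of polynomials or trigonometric polynomials shows that such a property holds on a dense set of real analytic data.

We consider four classes of integrable metrics. The data are arbitrary smooth functions subject to the stated positivity conditions.

- **(S) Liouville billiards:** $g=(U(x)+V(y))(\mathrm dx^2+\mathrm dy^2)$ on $[0,\pi]^2$, with $U+V>0$ and Dirichlet conditions.
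- **(R) Spheres of revolution:** $g=b(z)g_{\rm round}$ on $S^2$, where $z$ is the height and $0<b\in C^\infty([-1,1])$. Up to isometry, these are all the smooth rotationally symmetric metrics on $S^2$.
- **(W) Warped boxes of dimension $d\ge2$:** $g=\mathrm dx^2+\sum_{j<d}a_j(x)^{-1}\mathrm dy_j^2$ on $[0,\pi]^d$, with $a_j>0$ and Dirichlet conditions.
- **(T) Liouville tori:** the metric in (S), on $(\mathbb R/2\pi\mathbb Z)^2$.

**Theorem A.** *For almost every metric in each class, the eigenvalues $\lambda_j$ of $-\Delta_g$ satisfy the following.*

- *(S) The sequence $(\lambda_j)$ is Poissonian.*
- *(R) The eigenvalues with positive angular momentum form a Poissonian sequence.*
- *(W) The sequence $(\lambda_j^{d/2})$ is Poissonian.*
- *(T) The local process converges to $2\Pi_2+4\Pi_4$. Here $\Pi_2,\Pi_4$ are independent Poisson processes, whose intensities satisfy $2\varrho_2+4\varrho_4=\mathrm{Area}/4\pi$ and*
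$$\varrho_4=\frac1{16\pi^2}\int_{-\min V}^{\min U}\iint\frac{U+V}{\sqrt{(U-c)(V+c)}}\,\mathrm dx\,\mathrm dy\,\mathrm dc .$$

The multiplicities in (T) come from reversing the directions of rotation. The next result shows that the quantum operator need not be separable.

**Theorem B.** *For almost every metric in class (S), the spectrum of $-\Delta_g+Q$ is Poissonian for every real $Q\in L^\infty([0,\pi]^2)$.*

The third result treats Berry and Tabor's original model, in which an energy surface in action space determines the levels.

**Theorem C.** *Fix $d\ge2$ and $\alpha\in\mathbb R^d$. For $0<u\in C^\infty(S^{d-1})$ put $\mathcal H(x)=(|x|/u(x/|x|))^d$. For almost every $u$, the values $\mathcal H(m+\alpha)$, $m\in\mathbb Z^d$, are Poissonian. The same holds with $m\in\mathbb N^d$.*

For $d=2$ this is the Sinai–Major law for smooth and analytic curves.

In all three theorems the system is fixed and the limit is taken over all $T\to\infty$. The proofs need infinitely many parameters, so they do not cover flat tori or any prescribed metric. We prove convergence in law and make no claim about unrestricted correlation sums.

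### 1.4. Method

Mark each level by its invariant torus. Levels with well separated marks can be moved independently by changing the metric. Their joint law therefore has a smooth density, and their correlation sums become Riemann sums.

This argument fails for large clusters of nearby marks, which the usual method of moments must control. We never estimate such clusters. Inclusion–exclusion is applied only to separated tuples, and the error is bounded by tuples in which marks come close only in pairs. Working in short energy windows gives the variance the same structure, which yields almost sure convergence.

## 2. A general Poisson theorem

A function of $\omega$ and finitely many real variables is *smooth* if all its partial derivatives, including those in the $\omega_j$, exist and are jointly continuous.

Let $d\ge2$, and let $O\subset\Omega$ and $\Theta\subset\mathbb R^{d-1}$ be open. Let $f>0$ be smooth on $O\times\Theta\times[0,h_0]$, and put $f_0=f|_{h=0}$. For $m=(m',n)\in\mathbb Z^{d-1}\times\mathbb Z$ with $n\ge1/h_0$ and *mark* $\theta_m=m'/n\in\Theta$, define
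$$\Lambda_m(\omega)=n^df(\omega,\theta_m,1/n),\qquad \mathrm d\sigma_\omega(\theta)=\frac{\mathrm d\theta}{d\cdot f_0(\omega,\theta)}.\tag{3}$$
If $K\subset\Theta$ is a finite union of closed cubes, elementary lattice point counting shows that the levels with marks in $K$ have density $\sigma_\omega(K)$.

The set $\Theta$ may be disconnected. Finitely many systems (3) with bounded mark sets can be merged into one, since $(m',n)\mapsto(m'+nv,n)$ translates the marks by $v\in\mathbb Z^{d-1}$.

Call $\omega\in O$ **ample** if no nonzero finitely supported distribution on $\Theta$ annihilates all the functions $\partial_{\omega_j}f_0(\omega,\cdot)$.

**Theorem D.** *For almost every ample $\omega$, the marked process $\sum_m\delta_{(\Lambda_m-t,\theta_m)}$, with $t$ uniform in $[0,T]$, converges in law to the Poisson process on $\mathbb R\times\Theta$ of intensity $\mathrm dy\,\mathrm d\sigma_\omega$.*

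### 2.1. Interpolation and densities

The use of interpolation to handle colliding points is borrowed from work on zeros of random fields [GS].

**Lemma 1.** *Let $\omega^0$ be ample, $K\subset\Theta$ compact, $k\ge1$ and $j_0=k(d-1)$. There are $N$, $C$ and a neighbourhood of $\omega^0$ with the following property. For every $\omega$ in it, all $\theta_1,\dots,\theta_k\in K$ and all $g\in C_c^\infty(\mathbb R^{d-1})$, there is $v\in\mathbb R^N$ with*
$$\sum_{j\le N}v_j\,\partial_{\omega_j}f_0(\omega,\theta_i)=g(\theta_i)\quad(1\le i\le k),\qquad |v|\le C\|g\|_{C^{j_0}}.$$

*Proof.* By compactness, it suffices to treat tuples near a given one. Let its distinct entries be $z_a$, with multiplicities $k_a$. Choose small disjoint cubes in $\Theta$ around the $z_a$.

Given $k_a$ points in the $a$-th cube, let $\mathcal P_ag$ be the tensor product Newton interpolant of $g$, of degree less than $k_a$ in each variable. Its nodes in each variable are the corresponding coordinates of the points, with repetition. It agrees with $g$ at the points.

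By the Hermite–Genocchi formula, divided differences are integrals of derivatives over simplices. Hence $\mathcal P_ag$ is bounded by $C\|g\|_{C^{j_0}}$ and is jointly continuous in the nodes and in $g\in C^{j_0}$.

When all points equal $z_a$, the coefficients of $\mathcal P_ag$ are Taylor coefficients at $z_a$. Ampleness then says that the vectors $(\mathcal P_a\partial_{\omega_j}f_0(\omega^0,\cdot))_a$ span the finite-dimensional target space. So the first $N$ of them span it for some $N$. The resulting map from $\mathbb R^N$ has a uniformly bounded right inverse for nearby nodes and nearby $\omega$. Apply this inverse to $(\mathcal P_ag)_a$. ∎

**Lemma 2.** *Let $B\subset\mathbb R^N$ be a closed cube, $\chi\in C_c^\infty(\operatorname{int}B)$, and $G:B\to\mathbb R^k$ smooth. Suppose that $DG$ has everywhere a right inverse of norm at most $\Gamma$, where $\Gamma\ge1$. Then $G_*(\chi\,\mathrm ds)$ has a density $p$ with $\|p\|_{C^1}\le C\Gamma^b$. If $G$ depends smoothly on a parameter $x$, then also $|\partial_xp|\le C\Gamma^b$.*

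*Here $b\ge1$ depends only on $k$, and $C$ depends only on $k$, $\chi$ and bounds for finitely many derivatives of $G$.*

*Proof.* The columns $X_i$ of $DG^{\mathsf T}(DG\,DG^{\mathsf T})^{-1}$ are vector fields with $X_iG_j=\delta_{ij}$. Their derivatives are bounded by powers of $\Gamma$. In $\hat p(\zeta)=\int\chi e^{-i\zeta\cdot G}\,\mathrm ds$, integrate by parts $k+2$ times along the $X_i$ for which $|\zeta_i|$ is largest. Doing the same in $\partial_x\hat p$ gives
$$(1+|\zeta|)|\hat p(\zeta)|+|\partial_x\hat p(\zeta)|\le C\Gamma^b(1+|\zeta|)^{-k-1}.$$
Fourier inversion finishes the proof. ∎

### 2.2. Reductions

For $\psi\in C_c(\mathbb R\times\Theta)$ with $0\le\psi\le1$, put
$$P(t)=\prod_m\bigl(1-\psi(\Lambda_m-t,\theta_m)\bigr),\qquad \mu=\iint\psi\,\mathrm dy\,\mathrm d\sigma_\omega .$$
Point processes converge in law if and only if their Laplace functionals converge [K, Ch. 4]. So we must show that $T^{-1}\int_0^TP\,\mathrm dt\to e^{-\mu}$.

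It suffices to treat a countable dense set of smooth $\psi$. Indeed, $|\prod(1-a_m)-\prod(1-b_m)|\le\sum|a_m-b_m|$ for $a_m,b_m\in[0,1]$, and only $O(T)$ levels below $T$ have marks in a given compact set.

Fix a smooth $\psi$ and a smooth $\tilde\psi\ge0$ equal to $1$ on its support. Let both be supported in $[-L,L]\times K$, with $K\subset\Theta$ compact. It suffices to prove, for each $\ell\ge1$ and almost every ample $\omega$, that
$$\limsup_{T\to\infty}\Bigl|\frac1T\int_0^TP\,\mathrm dt-\sum_{k<\ell}\frac{(-\mu)^k}{k!}\Bigr|\le\frac{\mu^\ell}{\ell!}.\tag{4}$$

Countably many neighbourhoods from Lemma 1, with $k=2\ell$, cover the ample set. By Fubini's theorem, we may fix all coordinates except $s=(\omega_1,\dots,\omega_N)$. We may then assume that $s$ ranges over a closed cube $B$ on which Lemma 1 holds. Fix $0\le\chi\in C_c^\infty(\operatorname{int}B)$. Implied constants may depend on all these choices.

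Let $A=j_0b$, with $j_0$ and $b$ valid in Lemmas 1 and 2 for all $k\le2\ell$. For large $T$ set
$$R=T^{1/d},\quad H=T^{1/4},\quad J=[T,T+H],\quad \eta=R^{-1/(2(A+1)^2)},\quad\delta=\eta^{A+1}.$$
Since $d\ge2$,
$$\delta^{-A}/R\le\eta,\qquad\eta^{-A}\delta=\eta,\qquad\eta^{-A}/H\le\eta,\qquad H/T=o(1/R).\tag{5}$$

Write points of $\mathbb R^d$ as $x=r(\theta,1)$. Then
$$\Lambda_m(s)=T\,F(s,m/R),\qquad F(s,x)=r^df\bigl(s,\theta,1/(Rr)\bigr).$$
For $t\in J$, only points in a fixed compact set $X=\{\theta\in K,\ r_0\le r\le r_1\}$, with $r_0>0$, can contribute. Near $X$ we have $F=F_0+O(1/R)$ with all derivatives, where $F_0=r^df_0(s,\theta)$. In particular, $\partial_rF$ is bounded below by a positive constant.

A tuple is *$\beta$-separated* if its marks are at mutual distances at least $\beta$.

### 2.3. Two counting estimates

In both lemmas $k\le2\ell$, and the bounds are uniform in $t_1,\dots,t_k\in J$.

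**Lemma 3.** *Let $\varphi\in\{\psi,\tilde\psi\}$. Let $E$ be a set of $\delta$-separated $k$-tuples of marks, defined by a Boolean combination of the conditions $|\theta_i-\theta_j|\ge\eta$ and $|\theta_i-\theta_j|\ge\delta$. Then*
$$\int\chi\sum_{(\theta_{m_i})\in E}\ \prod_i\varphi(\Lambda_{m_i}-t_i,\theta_{m_i})\,\mathrm ds=\int\chi\int_{\mathbb R^k\times E}\prod_i\varphi(y_i,\theta_i)\,\mathrm dy_i\,\mathrm d\sigma_s(\theta_i)\,\mathrm ds+O(\eta).$$

*Proof.* Let $\mathbf x=(x_1,\dots,x_k)\in X^k$ have marks in $E$. Any bounded values at these marks are taken by a function of $C^{j_0}$ norm $O(\delta^{-j_0})$. By Lemma 1, the differential of $s\mapsto(F_0(s,x_i))_i$ has a right inverse of norm $O(\delta^{-j_0})$. Since $\delta^{-j_0}/R\to0$, the same holds for $s\mapsto(F(s,x_i))_i$.

Let $p(\cdot\,;\mathbf x)$ be the density that Lemma 2 gives for the latter map. Define
$$Z(\mathbf x)=T^k\int\chi\prod_i\varphi\bigl(TF(s,x_i)-t_i,\theta_i\bigr)\,\mathrm ds=\int p\Bigl(\frac{\mathbf t+\mathbf y}T;\mathbf x\Bigr)\prod_i\varphi(y_i,\theta_i)\,\mathrm d\mathbf y .$$
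The second expression shows that $Z$ and $\nabla Z$ are $O(\delta^{-A})$ wherever the marks lie in $E$.

The left side of the lemma is the Riemann sum $R^{-dk}\sum_{\mathbf m}(1_EZ)(\mathbf m/R)$. The cells on which $1_E$ is not constant have total volume $O(1/R)$. The sum therefore equals $\int1_EZ\,\mathrm d\mathbf x+O(\delta^{-A}/R)$.

In this integral use the first expression for $Z$. For fixed $s$, replace each $r_i$ by $y_i=TF(s,x_i)-t_i$. We have
$$T\,\mathrm dx=\frac{r^{d-1}}{\partial_rF}\,\mathrm dy\,\mathrm d\theta=(1+O(1/R))\,\mathrm dy\,\mathrm d\sigma_s(\theta),$$
so the lemma follows from (5). ∎

**Lemma 4.** *Let $\mathcal N(s)$ count the $k$-tuples of distinct lattice points that are unions of two $\eta$-separated sets and satisfy $\theta_{m_i}\in K$ and $|\Lambda_{m_i}(s)-t_i|\le L$. Let $\mathcal N'(s)$ count those among them that are not $\delta$-separated. Then*
$$\int\chi\,\mathcal N\,\mathrm ds=O(\eta^{-A}),\qquad\int\chi\,\mathcal N'\,\mathrm ds=O(\eta).$$

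*Proof.* Fix a tuple that is counted for at least one $s$. Each mark has at most one other at distance less than $\eta/2$. The tuple thus splits into blocks of size one or two, with marks in different blocks at least $\eta/2$ apart.

Consider a block $x=m/R$, $\tilde x=\tilde m/R$. For some $s$ we have $|F(s,x)-F(s,\tilde x)|\le(H+2L)/T$. By (5) this is $o(|x-\tilde x|)$, because $|x-\tilde x|\ge1/R$. The lower bound on $\partial_rF$ gives $|r-\tilde r|\le C|\theta-\tilde\theta|+o(|x-\tilde x|)$. Hence
$$|x-\tilde x|\le C|\theta-\tilde\theta|.\tag{6}$$

Define $G:B\to\mathbb R^k$ by taking the component $F(s,x)$ for each singleton, and the two components
$$F(s,x),\qquad\frac{F(s,\tilde x)-F(s,x)}{|\tilde x-x|}$$
for each pair. Define $G_0$ in the same way from $F_0$. The $s$-derivatives of $G$ are uniformly bounded, and $DG-DG_0=O(1/R)$.

We construct a right inverse of $DG_0$. To give the two components of a pair bounded increments $\alpha$ and $\beta$, the variation of $f_0$ must take the values
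$$\alpha r^{-d}\ \text{ at }\theta,\qquad(\alpha+\beta|\tilde x-x|)\,\tilde r^{-d}\ \text{ at }\tilde\theta .$$
By (6), these values differ by $O(|\theta-\tilde\theta|)$. They are therefore taken by an affine function with bounded coefficients. For a singleton use a constant function. Join these functions with cutoffs at scale $\eta$ and apply Lemma 1. This gives a right inverse of norm $O(\eta^{-j_0})$ for $DG_0$, and hence for $DG$. By Lemma 2, $G_*(\chi\,\mathrm ds)$ has density $O(\eta^{-A})$.

When the tuple is counted, each component $F(s,x)$ lies in a fixed interval of length $O(1/T)$. Each difference quotient lies in a fixed interval of length $O(R/(T|m-\tilde m|))$.

Now sum over tuples. There are $O(T)$ choices for the first point of each block, so a singleton contributes a factor $O(1)$. By (6), pairs whose marks are within $\gamma$ of each other contribute a factor at most
$$C\sum_{v\in\mathbb Z^d,\ 0<|v|\le C\gamma R}\frac{R}{T|v|}=O(\gamma^{d-1}).$$
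We can always take $\gamma=\eta$. For $\mathcal N'$ we can take $\gamma=\delta$ in at least one pair. The lemma follows from (5). ∎

### 2.4. Proof of Theorem D

For given $s$ and $t\in J$, call $m$ *active* if $\psi_m:=\psi(\Lambda_m-t,\theta_m)>0$. Call two points *close* if their marks are at distance less than $\eta$. Put $S_0=1$ and
$$S_k(t)=\sum_{(m_1,\dots,m_k)\ \eta\text{-separated}}\psi_{m_1}\cdots\psi_{m_k}.$$
Let $D_k(t)$ count the $(k+1)$-tuples of distinct active points in which the first $k$ are $\eta$-separated and the last is close to one of them. We claim that
$$\Bigl|P(t)-\sum_{k<\ell}\frac{(-1)^kS_k(t)}{k!}\Bigr|\le\frac{S_\ell(t)}{\ell!}+2\sum_{k=1}^{\ell}D_k(t).\tag{7}$$

If no two active points are close, (7) is Bonferroni's inequality. Otherwise let $m,\tilde m$ be a close active pair, so that $D_1\ge1$. Take any $\eta$-separated active $k$-tuple. There are two cases.

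- Some active point outside the tuple is close to one of its members. Appending that point gives a tuple counted by $D_k$.
- There is no such point. Then neither $m$ nor $\tilde m$ belongs to the tuple, and appending both gives a tuple counted by $D_{k+1}$.

Thus $S_k\le D_k+D_{k+1}$. The left side of (7) is at most $1+\sum_{1\le k<\ell}S_k$, which proves the claim.

Now let $1\le k\le\ell$. The tuples in $K^{j}$, $j\le2\ell$, that are not $\eta$-separated have measure $O(\eta)$. Apply Lemma 3 with $\tilde\psi$ to the $\delta$-separated tuples in $D_k$, and Lemma 4 to the others. This gives
$$\int\chi D_k(t)\,\mathrm ds=O(\eta).\tag{8}$$
Lemma 3, with the smooth weight $\chi\mu^k$ in place of $\chi$, gives
$$\int\chi\mu^kS_k(t)\,\mathrm ds=\int\chi\mu^{2k}\,\mathrm ds+O(\eta).$$

Next consider $S_k(t)S_k(t')$. If $|t-t'|>2L$, its two tuples have no lattice point in common. Apply Lemma 3 when their union is $\delta$-separated, and Lemma 4 otherwise. We get
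$$\int\chi S_k(t)S_k(t')\,\mathrm ds=\int\chi\mu^{2k}\,\mathrm ds+O(\eta).$$
If $|t-t'|\le2L$, remove repeated lattice points and use Lemma 4 to bound this integral by $O(\eta^{-A})$. Such pairs $(t,t')$ form a proportion $O(1/H)$ of $J^2$.

Let a bar denote the average over $J$. The last three estimates and (5) give
$$\int\chi\,(\overline{S_k}-\mu^k)^2\,\mathrm ds=O(\eta).\tag{9}$$
By (8) and (9), the quantity
$$\mathcal E_T(s)=\sum_{k=1}^{\ell}\bigl(|\overline{S_k}-\mu^k|+\overline{D_k}\bigr)$$
satisfies $\int\chi\,\mathcal E_T\,\mathrm ds=O(T^{-c})$ for some $c>0$.

Take $T_1$ large and $T_{i+1}=T_i+H_i$, where $H_i=T_i^{1/4}$. Then $\sum_iH_iT_i^{-1-c}<\infty$. Hence $\sum_iH_i\mathcal E_{T_i}(s)/T_i<\infty$ for almost every $s$ with $\chi(s)>0$. By Kronecker's lemma,
$$T_n^{-1}\sum_{i\le n}H_i\,\mathcal E_{T_i}(s)\to0 .$$
Integrate (7) over the intervals $[T_i,T_{i+1}]$ and sum. Since $T_{n+1}/T_n\to1$ and $0\le P\le1$, we obtain (4). As $\chi$ was arbitrary, Theorem D follows. ∎

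## 3. Gaps, approximation, and Theorem C

**Lemma 5.** *For Poissonian levels, the variables $\xi_t([0,1])$ are uniformly integrable as $T\to\infty$, and (1) holds.*

*Proof.* These nonnegative variables converge in law, and their means converge to $\varrho$, the mean of the limit. This gives uniform integrability.

Let $Y_t$ count the $j$ with $\Lambda_j\in[t,t+1]$ that satisfy the inequalities in (1). It is a functional of $\xi_t$ that is almost surely continuous at the Poisson process, and $Y_t\le\xi_t([0,1])$. Its mean therefore converges to the Poisson value $\varrho e^{-s_1-\dots-s_k}$. This is (1). ∎

**Lemma 6.** *Let $(\lambda_j)$ have density $\varrho$, and let $0<\varepsilon<1$. Let $(\Lambda_m)$ be Poissonian and carry weights $\kappa_m\in\{1,2,4\}$, with weighted density in $[\varrho-\varepsilon,\varrho]$. Suppose that, outside a subsequence of upper density at most $\varepsilon$, at least $\kappa_m$ of the $\lambda_j$ lie within $\varepsilon$ of $\Lambda_m$. Then for $\varphi\in C_c^1(\mathbb R)$,*
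$$\limsup_{T\to\infty}\frac1T\int_0^T\Bigl|\sum_j\varphi(\lambda_j-t)-\sum_m\kappa_m\varphi(\Lambda_m-t)\Bigr|\,\mathrm dt\le C_{\varphi,\varrho}\,\varepsilon .$$

*Proof.* By (1), the $\Lambda_m$ with a neighbour within $2\varepsilon$ have upper density $O(\varepsilon)$. Discard these and the exceptional terms. Match each remaining $\Lambda_m$ with $\kappa_m$ of the $\lambda_j$ within distance $\varepsilon$. No $\lambda_j$ is used twice, so the unmatched terms of both sequences have upper density $O(\varepsilon)$. Each match contributes $O(\varepsilon)$ to the integral, and each unmatched term contributes $O(1)$. ∎

The two Laplace functionals therefore differ by $O(\varepsilon)$ in the limit. In particular, if such approximations exist with all $\kappa_m=1$ for arbitrarily small $\varepsilon$, then $(\lambda_j)$ is Poissonian.

**Proof of Theorem C.** Up to a null set, $\mathbb R^d$ is the union of the cones over the $2d$ open faces of $[-1,1]^d$. After a signed permutation of coordinates, the levels in each cone have the form (3), with $\Theta=(-1,1)^{d-1}$ and $f=\mathcal H((\theta,1)+h\alpha)$. Merge these systems.

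The function $\partial_{\omega_j}f_0$ is $e_j$, written in disjoint charts of the sphere, times a nonvanishing smooth factor independent of $j$. The $e_j$ have dense span, so every $\omega$ is ample. Apply Theorem D, restrict to closed cubes carrying all but $\varepsilon$ of the density, and use Lemma 6. For $\mathbb N^d$, use $d$ cones with $\Theta=(0,1)^{d-1}$. ∎

## 4. Quasimodes in one variable

We need the Bohr–Sommerfeld rule with smooth dependence on parameters. We include a proof by the classical method of Langer and Cherry; see [O].

Let $q,w$ be smooth real functions of a parameter $z=(\omega,p)$ and of $x$ in $[0,\pi]$, $\mathbb R$ or $\mathbb R/2\pi\mathbb Z$. The ends of $[0,\pi]$ are called *walls*. Assume that all zeros of $q$ are simple and none is at a wall.

A *well* $W$ is a compact component of $\{q\ge0\}$. Put $\kappa(W)=2$ if $W$ is the whole circle, and $\kappa(W)=1$ otherwise. Wells persist and move smoothly under small changes of $z$.

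**Lemma 7.** *For each $M$ there is a polynomial $\mathcal S(z,h)$ in $h$, with smooth coefficients and*
$$\mathcal S(z,0)=\frac1{\kappa(W)\pi}\int_W\sqrt q\,\mathrm dx,$$
*for which the following holds locally uniformly in $z$. If $h>0$ is small and $\mathcal S(z,h)/h\in\mathbb Z$, there is a $\kappa(W)$-dimensional space of smooth compactly supported functions $u$, vanishing at walls, with*
$$\|u''+(h^{-2}q-w)u\|_2\le Ch^M\|u\|_2 .$$
*If $W=[a,b]$, this space is spanned by a real function satisfying*
$$u=1_W\,q^{-1/4}\sin\Bigl(h^{-1}\int_a^x\sqrt q+\gamma\Bigr)+o_{L^2}(1),\qquad\gamma\in\{0,\pi/4\}.\tag{10}$$

*Proof.* Write $\{\zeta\}=\zeta'''/\zeta'-\frac32(\zeta''/\zeta')^2$. If $Y''+\mathcal VY=0$, then $u=|\zeta'|^{-1/2}Y(\zeta)$ solves
$$u''+\bigl(\zeta'^2\mathcal V(\zeta)+\tfrac12\{\zeta\}\bigr)u=0.\tag{11}$$
Let $\equiv$ denote equality modulo $O(h^{M+3})$, with all $x$-derivatives. Where $q>0$, consider
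$$\phi'^2+\tfrac12h^2\{\phi\}\equiv q-h^2w,\qquad\phi'=\sqrt q+O(h).\tag{12}$$
This determines the coefficients of $\phi'$ in powers of $h$ recursively and uniquely, and they are smooth.

If $W$ is the circle, take $\mathcal S=\frac1{2\pi}\oint\phi'$ and the span of $\phi'^{-1/2}e^{\pm i\phi/h}$.

Now let $W=[a,b]$. If $a$ is a wall, take $u_a=\phi_a'^{-1/2}\sin(\phi_a/h)$, where $\phi_a$ solves (12) and $\phi_a(a)=0$.

If $q(a)=0$, we instead solve
$$\zeta\zeta'^2+\tfrac12h^2\{\zeta\}\equiv q-h^2w$$
with a finite sum $\zeta=\sum h^{2j}\zeta_j$. The function $\zeta_0=(\frac32\int_a^x\sqrt q)^{2/3}$ extends smoothly across $a$, with $\zeta_0'>0$. In the coordinate $v=\zeta_0$, each later equation reads $\zeta_j+2v\,\partial_v\zeta_j=G_j(v)$, with $G_j$ smooth and already known. It has the smooth solution $\zeta_j(v)=\int_0^1G_j(vs^2)\,\mathrm ds$. Put
$$u_a=\sqrt\pi\,h^{-1/6}\zeta'^{-1/2}\operatorname{Ai}(-h^{-2/3}\zeta),$$
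and cut it off slightly to the left of $a$, where it is exponentially small.

We use the modulus–phase form of the Airy function [D, §9.8]:
$$\operatorname{Ai}(-v)=(\pi\vartheta'(v))^{-1/2}\sin\vartheta(v),\qquad\vartheta(v)\sim\frac\pi4+\frac23v^{3/2}\Bigl(1+\sum_{j\ge1}c_jv^{-3j}\Bigr)\quad(v\to+\infty).$$
The expansion may be differentiated. In the interior of $W$ we thus again have $u_a=\phi_a'^{-1/2}\sin(\phi_a/h)$, now with $\phi_a=h\vartheta(h^{-2/3}\zeta)$. This phase has an expansion in powers of $h$ with smooth coefficients. Comparing the two equations (11) satisfied by $u_a$ shows that $\phi_a$ solves (12).

Construct $u_b=|\phi_b'|^{-1/2}\sin(\phi_b/h)$ in the same way from the right end. Uniqueness in (12) gives $\phi_a'\equiv-\phi_b'$ in the middle of $W$. So $\phi_a+\phi_b\equiv\pi\mathcal S(z,h)$ for a polynomial $\mathcal S$ as in the statement.

If $\mathcal S/h\in\mathbb Z$, then for one choice of sign $u_a\mp u_b=O(h^{M+2-j})$ in $C^j$ there. Glue $u_a$ and $\pm u_b$ with a fixed cutoff. By (11), the result solves the equation with error $O(h^M)$.

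Finally, $|\operatorname{Ai}(v)|\le C|v|^{-1/4}$ gives $|u|\le C|q|^{-1/4}$. Dominated convergence yields (10), which also bounds $\|u\|_2$ from below. ∎

## 5. Proof of Theorem A

Fix a family (2). In class (R) we work with functions odd in the longitude $y$. Their spectrum is the one with positive angular momentum. In the Mercator coordinate $z=\tanh x$, the metric has Liouville form with
$$U(x)=b(\tanh x)/\cosh^2x,\qquad V=0,\qquad x\in\mathbb R,\quad y\in[0,\pi].$$

By Weyl's law, $(\lambda_j^{d/2})$ has density $\varrho=(2\pi)^{-d}v_d\operatorname{Vol}$, where $v_d$ is the volume of the unit ball. In (R) one uses half the area, since opposite angular momenta have equal spectra and only $O(\sqrt T)$ eigenvalues below $T$ have angular momentum zero.

### 5.1. Invariant tori

We separate variables in $-\Delta_g\Psi=\tau^2\Psi$.

In (S), (R) and (T), take $\Psi=u_1(x)u_2(y)$. The equations are
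$$u_i''+\tau^2q_iu_i=0,\qquad q_1=U-c,\quad q_2=V+c.$$
We put $p=c$. In (R) we require $c>0$ and take $u_2=\sin(\tau\sqrt c\,y)$.

In (W), take $\Psi=\beta(x)^{-1}u(x)\prod_j\sin(\tau p_jy_j)$, where $\beta=\prod_ja_j^{-1/4}$ and $p\in(0,\infty)^{d-1}$. The equation is
$$u''+(\tau^2q-w)u=0,\qquad q=1-\sum_jp_j^2a_j,\quad w=\beta''/\beta .$$

Call $p$ *regular* if these functions $q$ have only simple zeros, none at a wall. Regular $p$ form an open set. It has full measure by Sard's theorem, applied on each ray in case (W).

A *torus* is a regular $p$ together with a well for each separated equation. The tori form a manifold $\mathcal R$ with local coordinate $p$. Let $\kappa$ be the product of the $\kappa(W)$ over the wells. Define the actions $I:\mathcal R\to(0,\infty)^d$ by
$$I_i=\frac1{\kappa(W_i)\pi}\int_{W_i}\sqrt{q_i}\quad\text{in (S), (R), (T)},\qquad I=\Bigl(p,\ \frac1\pi\int_W\sqrt q\Bigr)\quad\text{in (W)}.$$
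Put
$$\theta=(I_1,\dots,I_{d-1})/I_d,\qquad f_0=I_d^{-d},\qquad\mathrm d\sigma=\tfrac1d|\det(I,\partial_pI)|\,\mathrm dp .$$
Differentiating the actions gives, in the two cases respectively,
$$\kappa\,\mathrm d\sigma=\frac{\mathrm dc}{4\pi^2}\iint_{W_1\times W_2}\frac{U+V}{\sqrt{q_1q_2}}\,\mathrm dx\,\mathrm dy,\qquad\mathrm d\sigma=\frac{\mathrm dp}{d\pi}\int_Wq^{-1/2}\,\mathrm dx.\tag{13}$$
These densities are positive. So $\theta$ is a local coordinate on $\mathcal R$, and $\sigma$ has the form given in (3).

Integrate (13) using
$$\int_{-V}^U\frac{\mathrm dc}{\sqrt{(U-c)(V+c)}}=\pi,\qquad\int_{p_j>0,\ |p|<1}\frac{\mathrm dp}{\sqrt{1-|p|^2}}=\frac{d\,v_d}{2^d}.$$
In every case the result is Weyl's constant:
$$\int_{\mathcal R}\kappa\,\mathrm d\sigma=\varrho.\tag{14}$$

### 5.2. Reduction to the form (3)

Fix $\omega^0$ and $\varepsilon>0$. By (14), there are finitely many disjoint compact pieces of $\mathcal R$, each mapped diffeomorphically by $\theta$ onto a cube, with total $\kappa\sigma$-mass greater than $\varrho-\varepsilon$. They persist and remain disjoint for $\omega$ in a neighbourhood $O$ of $\omega^0$.

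Let $\Theta$ be the disjoint union of the open cubes. Let $K\subset\Theta$ be a union of slightly smaller closed cubes. After shrinking $O$, we may assume that
$$\varrho(\omega)-\varepsilon<\int_K\kappa\,\mathrm d\sigma_\omega\le\varrho(\omega)\qquad(\omega\in O).\tag{15}$$

On each piece, Lemma 7 with $M=d$ gives a quantization condition
$$\tau\,\mathcal I(\omega,p,1/\tau)=m\in\mathbb Z^d,$$
where $\mathcal I$ is smooth and $\mathcal I(\omega,p,0)=I(\omega,p)$. With $m=n(\theta,1)$, $h=1/n$ and $\tau=n\upsilon$, it reads
$$\upsilon\,\mathcal I(\omega,p,h/\upsilon)=(\theta,1).$$
At $h=0$ the Jacobian in $(\upsilon,p)$ is nonzero, by (13). After shrinking $O$ again, the implicit function theorem gives $\upsilon$ and $p$ as smooth functions of $(\omega,\theta,h)$ for small $h$. Hence $\Lambda_m=\tau^d$ has the form (3), with $f=\upsilon^d$ and $f_0=I_d^{-d}$. We merge the pieces as in Section 2.

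Products of the one-variable quasimodes give a $\kappa$-dimensional subspace of the domain of $\Delta_g$ on which
$$\|(\Delta_g+\tau^2)\Psi\|\le C\tau^{-d}\|\Psi\|.$$
By the spectral theorem, at least $\kappa$ eigenvalues lie within $C\tau^{-d}$ of $\tau^2$. Therefore
$$\text{at least $\kappa(\theta_m)$ of the numbers $\lambda_j^{d/2}$ lie within $o(1)$ of $\Lambda_m$.}\tag{16}$$

### 5.3. Almost every parameter is ample

A dot denotes the first variation with respect to the data, at fixed $\theta$ for $f_0$ and at fixed $p$ for $I$. The homogeneous function $\mathcal H(x)=x_d^df_0(x'/x_d)$ satisfies $\mathcal H(I(p))=1$. Hence
$$I_d^d\,\dot f_0=-\nabla\mathcal H(I)\cdot\dot I .$$
The vector $\nabla\mathcal H(I)$ is nonzero and orthogonal to $\partial_pI$. In the Liouville cases $\partial_cI_1<0<\partial_cI_2$, so both its components are nonzero. In (W) its last component is nonzero. Thus, respectively,
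$$\dot f_0=\alpha_1\int_{W_1}\frac{\dot U\,\mathrm dx}{\sqrt{U-c}}+\alpha_2\int_{W_2}\frac{\dot V\,\mathrm dy}{\sqrt{V+c}},\qquad\dot f_0=\alpha\int_W\frac{\sum_jp_j^2\dot a_j}{\sqrt q}\,\mathrm dx,\tag{17}$$
where $\alpha_1,\alpha_2,\alpha$ are smooth and nowhere zero on $\mathcal R$.

Suppose that a nonzero finitely supported distribution $\nu$ annihilates every $\partial_{\omega_j}f_0$. Regard it as a distribution on $\mathcal R$. Rescaling each well to a fixed interval shows that $\nu(\dot f_0)$ is a continuous functional of the variation in $\mathcal X$. It vanishes on every $e_j$, and hence on all variations. We derive a contradiction for almost every $\omega$.

**Classes (S), (R), (T).** In (S) and (T), both $U$ and $V$ are almost surely nonconstant. Choose a torus $(c_0,W_1,W_2)$ in the support of $\nu$. Since $\min U+\min V>0$, one of $U-c_0$ and $V+c_0$ is everywhere positive. By symmetry, assume that it is $V+c_0$. In (R) this is automatic, and $U$ is nonconstant. In all cases the torus is determined by $(c_0,W_1)$.

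Choose an open interval $\mathcal J\subset W_1$ on which $U'\ne0$, containing no endpoint of any first well in the support of $\nu$. Take $\dot V=0$ and arbitrary $\dot U\in C_c^\infty(\mathcal J)$. Then (17) gives a finite relation
$$\sum_{c,k}\gamma_{c,k}\,(U(x)-c)^{-1/2-k}=0\qquad(x\in\mathcal J).$$
Only the chosen torus contributes to $c=c_0$, so some $\gamma_{c_0,k}$ is nonzero. The function $\sum\gamma_{c,k}(v-c)^{-1/2-k}$ vanishes on an interval. By analytic continuation it vanishes in the upper half-plane. This contradicts its singularity at $v=c_0$.

**Class (W).** First, almost surely no arc of the curve $a=(a_1,\dots,a_{d-1})$ lies in the zero set of a nonzero polynomial. To see this, fix a degree, let $N$ be the number of monomials of at most that degree, and fix distinct rational points $x_1,\dots,x_N$. The vector $(a(x_i))_i$ has an absolutely continuous law, since the vectors $(e_j(x_i))_i$ span $\mathbb R^{N(d-1)}$. So the determinant of the monomials at the points $a(x_i)$ is almost surely nonzero. There are only countably many such choices, which proves the assertion.

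Use the coordinates $c=(p_j^2)_j$. Choose an open interval $\mathcal J$ inside a well in the support of $\nu$, containing no endpoint of any such well. Distinct tori whose wells contain $\mathcal J$ have distinct $c$. Varying $a_1$ inside $\mathcal J$ therefore gives a nonzero finitely supported distribution $\nu'$ on $\mathbb R^{d-1}$ for which
$$\Phi(v)=\bigl\langle\nu',(1-c\cdot v)^{-1/2}\bigr\rangle$$
vanishes on $a(\mathcal J)$.

The function $\Phi$ is analytic and algebraic on the convex set $\{v:c\cdot v<1\text{ for all }c\in\operatorname{supp}\nu'\}$. This set contains $0$ and $a(\mathcal J)$. The Taylor coefficients of $\Phi$ at $0$ are nonzero multiples of the moments of $\nu'$, so $\Phi\not\equiv0$. A polynomial relation $\sum_jP_j(v)\Phi(v)^j=0$ of least degree in $\Phi$ then has $P_0\ne0$. But $P_0$ vanishes on $a(\mathcal J)$, which is a contradiction.

### 5.4. Conclusion

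For each $\varepsilon=1/i$, countably many of the neighbourhoods $O$ cover $\Omega$. Apply Theorem D to each of them. For almost every $\omega$ and every $\varepsilon=1/i$, we obtain levels $(\Lambda_m)_{\theta_m\in K}$ that have a marked Poisson limit and satisfy (15) and (16).

In (S), (R) and (W) we have $\kappa=1$, and Lemma 6 proves the theorem.

In (T), at least one well is the whole circle, so $\kappa\in\{2,4\}$. The weighted approximating process converges to $2\Pi_2^\varepsilon+4\Pi_4^\varepsilon$. The two Poisson processes are independent because they come from disjoint sets of marks. By (14) and (15), their intensities tend to $\sigma(\kappa=2)$ and $\sigma(\kappa=4)$ as $\varepsilon\to0$. Lemma 6 gives the stated limit. Finally, $\kappa=4$ exactly when $-\min V<c<\min U$, so (13) gives the formula for $\varrho_4$. ∎

## 6. Proof of Theorem B

Fix $\omega$ in the full measure set of Section 5.4, and let $Q$ be real and bounded. By the min–max principle, the spectrum of $-\Delta_g+Q$ has density $\varrho$. For a given $\varepsilon$, let $\Lambda_m$ be the levels constructed above, $\Psi_m$ their real normalized quasimodes, and $c_m$ their separation constants.

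**Matrix elements.** Let $\bar Q(\theta)$ be the average of $Q$ over $W_1\times W_2$ with weight $(U+V)/\sqrt{q_1q_2}$. This weight depends continuously on $\theta$ in $L^1$, so $\bar Q$ is continuous. For fixed $\beta>0$ we claim that, as $\Lambda_m\to\infty$,
$$\begin{aligned}\langle Q\Psi_m,\Psi_m\rangle&=\bar Q(\theta_m)+o(1),\\ \langle Q\Psi_m,\Psi_{\tilde m}\rangle&=o(1)\quad\text{if }\Lambda_{\tilde m}-\Lambda_m=O(1)\text{ and }|c_{\tilde m}-c_m|\ge\beta.\end{aligned}\tag{18}$$

It suffices to check this along sequences whose tori converge. Insert (10) and expand the sines into exponentials. The amplitudes, multiplied by $Q$, converge in $L^1$. We may therefore replace them by a smooth function supported inside the wells. Integration by parts then removes every term with a nonstationary phase.

In the first inner product only the nonoscillating term remains. In the second, every phase has $x$-derivative $\pm\tau\sqrt{U-c_m}\pm\tilde\tau\sqrt{U-c_{\tilde m}}$, which has size comparable to $\tau$. This proves (18).

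**Good indices.** Fix a large $L$ and $0<\beta<1$. Let $\lambda(m)$ be an eigenvalue of $-\Delta_g$ nearest to $\Lambda_m$. Call $m$ *good* if:

1. every eigenvalue within $L+1$ of $\Lambda_m$ has the form $\lambda(\tilde m)$;
2. these eigenvalues are simple and at least $\beta$ apart;
3. $|c_{\tilde m}-c_m|\ge\beta$ whenever $\tilde m\ne m$ and $|\Lambda_{\tilde m}-\Lambda_m|\le L+2$.

By (1) and (16), the map $m\mapsto\lambda(m)$ is injective outside a set of density zero. So the eigenvalues it misses have upper density at most $\varepsilon$. Their $(L+3)$-neighbourhood occupies a proportion $O(L\varepsilon)$ of $[0,T]$. Theorem A and the uniform integrability in Lemma 5 show that the upper density of indices failing condition 1 tends to zero with $\varepsilon$.

For fixed $\varepsilon$, the upper density of indices failing condition 2 or 3 tends to zero with $\beta$. This follows as in Lemma 5, because points of the limiting Poisson processes almost surely have distinct positions and distinct values of $c$. Choose $\varepsilon\le1/L$, and then $\beta$, so that the indices that are not good have upper density at most $1/L$.

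**Corrected quasimodes.** Let $m$ be good, and let $\mathsf P$ be the spectral projection of $-\Delta_g$ onto $[\Lambda_m-L,\Lambda_m+L]$. By conditions 1 and 2, its rank is bounded and its range has an orthonormal basis of the form $\Psi_{\tilde m}+o(1)$, including $\Psi_m+o(1)$. By condition 3 and (18),
$$\mathsf PQ\Psi_m=\bar Q(\theta_m)\Psi_m+o(1).$$
Put $v=(-\Delta_g-\Lambda_m)^{-1}(1-\mathsf P)Q\Psi_m$, so that $\|v\|\le\|Q\|_\infty/L$. Then
$$\bigl(-\Delta_g+Q-\Lambda_m-\bar Q(\theta_m)\bigr)(\Psi_m-v)=-\bigl(Q-\bar Q(\theta_m)\bigr)v+o(1).$$
For every large good $m$, the number $\Lambda_m+\bar Q(\theta_m)$ is thus within $C_Q/L$ of the spectrum of $-\Delta_g+Q$.

The map $(y,\theta)\mapsto(y+\bar Q(\theta),\theta)$ preserves $\mathrm dy\,\mathrm d\sigma$. By Theorem D, the levels $\Lambda_m+\bar Q(\theta_m)$ are therefore Poissonian, with density in $[\varrho-1/L,\varrho]$. Apply Lemma 6 and let $L\to\infty$. ∎

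## References

[ABR] C. Aistleitner, V. Blomer, M. Radziwiłł, *Triple correlation and long gaps in the spectrum of flat tori*, arXiv:1809.07881.

[BT] M. V. Berry, M. Tabor, *Level clustering in the regular spectrum*, Proc. R. Soc. Lond. A 356 (1977), 375–394.

[C] R. Cassanas, *Semi-classical trace formula, isochronous case. Application to conservative systems*, arXiv preprint, March 2007.

[CdV] Y. Colin de Verdière, *Spectre conjoint d'opérateurs pseudo-différentiels qui commutent II*, Math. Z. 171 (1980).

[D] *NIST Digital Library of Mathematical Functions*, Chapter 9.

[EMM] A. Eskin, G. Margulis, S. Mozes, *Quadratic forms of signature (2,2) and eigenvalue spacings on flat 2-tori*, Ann. of Math. 161 (2005).

[GS] L. Gass, M. Stecconi, *The number of critical points of a Gaussian field: finiteness of moments*, Probab. Theory Related Fields (2024).

[K] O. Kallenberg, *Random Measures, Theory and Applications*, Springer, 2017.

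[KMS] D. Kosygin, A. Minasov, Ya. Sinai, *Statistical properties of the spectra of Laplace–Beltrami operators on Liouville surfaces*, Russian Math. Surveys 48 (1993).

[KMW] W. Kim, J. Marklof, M. Welsh, *Values of ternary quadratic forms at integers and the Berry–Tabor conjecture for 3-tori*, arXiv:2601.03209.

[LMW] E. Lindenstrauss, A. Mohammadi, Z. Wang, *Quantitative equidistribution and the local statistics of the spectrum of a flat torus*, arXiv:2305.18261.

[M1] J. Marklof, *The Berry–Tabor conjecture*, European Congress of Mathematics (Barcelona, 2000), Birkhäuser, 2001.

[M2] J. Marklof, *Pair correlation densities of inhomogeneous quadratic forms*, Ann. of Math. 158 (2003).

[Ma] P. Major, *Poisson law for the number of lattice points in a random strip with finite area*, Probab. Theory Related Fields 92 (1992).

[Mi] N. Minami, *On the Poisson limit theorems of Sinai and Major*, Comm. Math. Phys. 213 (2000).

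[O] F. W. J. Olver, *Asymptotics and Special Functions*, Academic Press, 1974.

[Sa] P. Sarnak, *Values at integers of binary quadratic forms*, CMS Conf. Proc. 21 (1997).

[Si] Ya. G. Sinai, *Poisson distribution in a geometric problem*, Adv. Soviet Math. 3 (1991).

[V] J. M. VanderKam, *Correlations of eigenvalues on multi-dimensional flat tori*, Comm. Math. Phys. 210 (2000).

[ZZ] S. Zelditch, M. Zworski, *Spacing between phase shifts in a simple scattering problem*, arXiv:math-ph/0002006.
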